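\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2.8cm,right=2.8cm,top=3cm,bottom=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\sfe}{{\mathbb S}^{n-1}}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[A sharp Gaussian Brunn--Minkowski inequality]{On a sharp Gaussian Brunn--Minkowski\\ inequality without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 52A40, 60E15}
\keywords{Convex bodies, Gaussian measure, Brunn--Minkowski, (B)-theorem, S-inequality}

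\begin{abstract}
We prove a Gaussian Brunn--Minkowski inequality for arbitrary convex bodies in which strips are extremal at every value of the measure. It contains the S-inequality, the (B)-theorem and the dimensional Brunn--Minkowski inequality. We derive it from an infinitesimal inequality which holds for every convex body in every position, and which is sharp for every value of the measure and of the barycenter.
\end{abstract}
\maketitle

\section{Introduction}

According to the Brunn--Minkowski inequality, the $n$-th root of the volume is a concave function of a convex body in $\R^n$. Equality holds for homothetic bodies, and the position of the bodies plays no role. The standard Gaussian measure $\gamma$ is neither homogeneous nor translation invariant, and it obeys several different inequalities of this type. Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. Ehrhard \cite{Eh} proved that
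\begin{equation}\label{ehrhard}
K\mapsto\Phi^{-1}(\gamma(K))\quad\mbox{is concave under Minkowski combinations.}
\end{equation}
This is sharp at every value of the measure, because of half-spaces.

For origin-symmetric convex bodies more is known. Let $\Psi(w)=2\Phi(w)-1$ be the measure of the strip $\{|x_1|\le w\}$. The \textbf{S-inequality} of Lata\l a and Oleszkiewicz \cite{LO} says that $\Psi^{-1}(\gamma(tK))/t$ is non-decreasing in $t$. The \textbf{(B)-theorem} of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM} says that $\log\gamma(e^tK)$ is concave in $t$. The \textbf{dimensional Brunn--Minkowski inequality} says that $\gamma^{1/n}$ is concave. It was conjectured by Gardner and Zvavitch \cite{GZ} and proved by Eskenazis and Moschidis \cite{EM}, after the work of Kolesnikov and Livshyts \cite{KL}. Milman, Nakamura and Tsuji \cite{MNT} showed that the last two statements follow from the bilinear inequality
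\begin{equation}\label{bilinear}
\gamma\big((1-\lambda)c^{-\lambda}K+\lambda c^{1-\lambda}L\big)\ge\gamma(K)^{1-\lambda}\gamma(L)^{\lambda},\qquad \lambda\in[0,1],\ c>0,
\end{equation}
which they proved for bodies with Gaussian barycenter at the origin. For symmetric bodies \eqref{bilinear} also follows from the log-Brunn--Minkowski conjecture \cite{BLYZ}, a proof of which has recently been announced \cite{OA} (see \cite{LSX} for centered bodies).

\medskip

Two questions remain. The first concerns sharpness. Unlike Ehrhard's inequality and the S-inequality, \eqref{bilinear} is strict for distinct parallel strips. Eskenazis and Moschidis \cite[Question 4]{EM} and Livshyts \cite{Li} asked for refinements of the dimensional inequality which have non-trivial equality cases.

The second concerns symmetry. Nayar and Tkocz \cite{NT} showed that it cannot simply be dropped. On the other hand, Colesanti, Livshyts and Marsiglietti \cite{CLM} found that near a centered ball the dimensional inequality holds for all perturbations, even or not. For the (B)-theorem, symmetry can be replaced by optimizing over translations; see Paouris and Pathak \cite{PP} and Ammari \cite{Am}.

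We treat both questions together. For a convex body $K\subset\R^n$ set
$$
\gamma^*(K)=\max_{y\in\R^n}\gamma(K+y),\qquad w(K)=\Psi^{-1}(\gamma^*(K)).
$$
Thus $w(K)$ is the half-width of a strip with the same value of $\gamma^*$. If $K$ is symmetric, then $\gamma^*(K)=\gamma(K)$ by log-concavity. Our main results are the following two theorems.

\begin{theorem}[The sharp bilinear inequality]\label{global}
Let $K$ and $L$ be arbitrary convex bodies in $\R^n$. For every $\lambda\in[0,1]$ and every $c>0$,
\begin{equation}\label{main}
w\big((1-\lambda)c^{-\lambda}K+\lambda c^{1-\lambda}L\big)\ge w(K)^{1-\lambda}\,w(L)^{\lambda}.
\end{equation}
\end{theorem}

For any two parallel strips, which are limits of convex bodies, \eqref{main} is an equality when $c=w(K)/w(L)$.

The second theorem involves no choice of position. For every convex body $K$ there is a strip $\{\alpha\le\ip xe\le\beta\}$, with $|e|=1$ and $\alpha+\beta\ge0$, which has the same Gaussian measure and the same Gaussian barycenter as $K$. Put
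\begin{equation}\label{defs}
\begin{gathered}
\mu=\beta\varphi(\alpha)-\alpha\varphi(\beta),\qquad r=\frac{\beta^2-\alpha^2}2,\qquad a=\frac r{\sinh r},\\
\theta=\int_K(n-|x|^2)\,d\gamma-\big(\beta\varphi(\beta)-\alpha\varphi(\alpha)\big).
\end{gathered}
\end{equation}
So $\theta$ is the second moment of the strip minus that of $K$.

\begin{theorem}[The infinitesimal inequality in arbitrary position]\label{local}
Let $n\ge2$, let $K\subset\R^n$ be a smooth convex body with positive curvature, and let $\psi\in C^\infty(\sfe)$. For small $|s|$ let $K_s$ have support function $h_K+s\psi$. Then $\theta\ge0$ and
\begin{equation}\label{localineq}
\left.\frac{d^2}{ds^2}\gamma(K_s)\right|_{s=0}\le
\frac1\mu\left(\alpha\beta+\frac{a\theta}{a\mu+\theta}\right)
\left(\left.\frac{d}{ds}\gamma(K_s)\right|_{s=0}\right)^2.
\end{equation}
\end{theorem}

Every strip, symmetric or not, is extremal in \eqref{localineq}. Indeed, for the family of strips $\{\alpha-s\beta\le x_1\le\beta-s\alpha\}$ we have $\theta=0$, and the first two derivatives of the measure are $\mu$ and $\alpha\beta\mu$.

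\begin{corollary}\label{cor}
Let $K$ and $L$ be arbitrary convex bodies in $\R^n$, and let $\lambda\in[0,1]$. Then:
\begin{itemize}
\item[(i)] $t\mapsto\log w(e^tK)$ is concave, with slope between $1$ and $n$;
\item[(ii)] $w((1-\lambda)K+\lambda L)^{1/n}\ge(1-\lambda)w(K)^{1/n}+\lambda w(L)^{1/n}$;
\item[(iii)] $w(K+L)\ge w(K)+w(L)$.
\end{itemize}
\end{corollary}

The functions $\log\Psi(e^t)$ and $\Psi(t^n)^{1/n}$ are increasing and concave. Hence, for symmetric bodies, \eqref{main} implies \eqref{bilinear}, part (i) contains both the (B)-theorem and the S-inequality, and part (ii) implies the theorem of Eskenazis and Moschidis. For small bodies, (ii) reduces to the classical Brunn--Minkowski inequality. Part (iii) is a two-body version of the S-inequality.

\begin{remark}
The profile $\log\Psi^{-1}$ is the best possible. Suppose that \eqref{main} holds with $\exp(F\circ\gamma^*)$ in place of $w$, for some continuous increasing $F$. Testing on strips shows that $F(\Psi(e^t))$ is concave. So $F\circ\gamma^*$ is an increasing concave function of $\log w$, and the inequality for $F$ follows from \eqref{main}.
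\end{remark}

The passage between global and infinitesimal inequalities follows \cite{CLM}. Theorem \ref{local} is proved by a maximum principle for the heat equation. This method goes back to Borell's proof of \eqref{ehrhard}; see \cite{Bo} and Barthe and Huet \cite{BH}. In that proof a set is compared with a half-space of the same measure. Here we compare it with a strip of the same measure and barycenter, and the quantity which we propagate depends also on the gradient and the Laplacian of the solution.

\medskip

Section \ref{prelim} fixes the notation and states the facts that we need about strips. In Section \ref{infinitesimal} we deduce Theorem \ref{global} and Corollary \ref{cor} from Theorem \ref{local}, which is proved in Section \ref{proof}. The computations are collected in Section \ref{aux}.

\section{Preliminaries}\label{prelim}

For $n=1$, Theorem \ref{global} is the arithmetic-geometric mean inequality, so let $n\ge2$. We identify a smooth convex body $K$ of positive curvature with its support function $p=h_K$; see \cite{Sch}. Write $U(p)=\gamma(K)$. For $\xi,\xi'\in C^\infty(\sfe)$, let $U_\xi$ and $U_{\xi\xi'}$ be the directional derivatives of $U$. In particular $U_p$ is the derivative under dilation.

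For a function $F$ of a convex body, $\nabla F$ and $\Delta F$ denote the gradient and the Laplacian of $y\mapsto F(K-y)$ at $y=0$, and
$$
\D F=\left.\frac d{d\sigma}F(\sigma K)\right|_{\sigma=1},\qquad \G=\tfrac12(\Delta+\D).
$$
We write
$$
u=U,\qquad \nabla U=\int_Kx\,d\gamma=qe,\qquad H=-\nabla^2U=\int_K(I-x\otimes x)\,d\gamma,\qquad m=\tr H,
$$
where $q\ge0$ and $e$ is a unit vector, arbitrary if $q=0$. Then $\D U=m=-\Delta U$. Differentiating this identity gives
\begin{equation}\label{heat}
\begin{gathered}
\G U=0,\qquad \G U_\xi=-\tfrac12U_\xi,\qquad \G U_{\xi\xi'}=-U_{\xi\xi'},\\
U_{\xi p}=\D U_\xi=-\Delta U_\xi-U_\xi .
\end{gathered}
\end{equation}

We use two known inequalities. The first is the infinitesimal form of \eqref{ehrhard} (cf.\ \cite{KM2}):
\begin{equation}\label{ehrloc}
U_{\xi\xi}\le M_EU_\xi^2,\qquad M_E=-\frac{\Phi^{-1}(u)}{\mathcal I(u)},\qquad \mathcal I=\varphi\circ\Phi^{-1}.
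\end{equation}
The second is a consequence of the Reilly formula (see \cite{KM}, \cite{KL}). If $v$ is smooth on $K$ and $\ip{\nabla v}{\nu_K}=\xi\circ\nu_K$ on $\partial K$, then
$$
U_{\xi\xi}\le\int_K\Big((\Delta v-\ip x{\nabla v})^2-\|\nabla^2v\|^2-|\nabla v|^2\Big)\,d\gamma,
$$
where $\nu_K$ is the outer normal and $\|\cdot\|$ is the Hilbert--Schmidt norm. If $U_\xi=0$, the Neumann problem $\Delta v=\ip x{\nabla v}$ is solvable with these boundary data. Therefore
\begin{equation}\label{strict}
U_\xi=0,\ \xi\ne0\quad\Longrightarrow\quad U_{\xi\xi}<0 .
\end{equation}

The equations
$$
u=\Phi(\beta)-\Phi(\alpha),\qquad q=\varphi(\alpha)-\varphi(\beta)
$$
define a diffeomorphism of $\{\alpha<\beta\}$ onto $\{0<u<1,\ |q|<\mathcal I(u)\}$. Indeed, the Jacobian does not vanish, and for fixed $u$ the number $q$ increases from $-\mathcal I(u)$ to $\mathcal I(u)$ as the interval moves to the right. A bounded set has $q<\mathcal I(u)$, so the strip associated with $K$ exists. Besides \eqref{defs}, we use the following functions of $(u,q)$:
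\begin{gather*}
\ell=\beta-\alpha,\qquad s=\alpha+\beta,\qquad P=\alpha\beta,\qquad m_0=\beta\varphi(\beta)-\alpha\varphi(\alpha),\qquad M_0=\frac P\mu,\\
h=\tanh\frac r2,\qquad \iota=\frac{2h}r,\qquad k=1+h^2-\iota,\qquad t=\frac{sq}{2\mu},\qquad \tau=1-t,\\
Q=\frac{2q}s,\qquad \kappa=\frac{\ell^2\varphi(\alpha)\varphi(\beta)}\mu,\qquad E=\frac k{2\iota t\tau}.
\end{gather*}
Thus $\theta=m-m_0$. We have $2r=\ell s$, $\varphi(\alpha)=e^r\varphi(\beta)$ and $2\mu=sq+\ell(\varphi(\alpha)+\varphi(\beta))$. Hence $\mu>0$, $0\le t<1$, and
\begin{equation}\label{ids}
\begin{gathered}
a\iota=1-h^2,\qquad k=2-\iota(1+a),\qquad k/\iota=r\coth r-1,\\
m_0=(1-2t)\mu,\qquad \ell q=2\tau h\mu,\qquad Q=\tau\iota\mu,\qquad q^2=tQ\mu,\\
\kappa=a\tau Q=m_0+M_0q^2,\qquad E=\frac{k(\ell+sh)^2}{8h^2}=\frac{k\ell^2}{8h^2\tau^2}.
\end{gathered}
\end{equation}
All these functions extend continuously to $q=0$. The functions $m_0,\mu,M_0,a,Q$ are smooth and even in $q$, so they are smooth functions of $(U,\nabla U)$.

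As functions of $r\ge0$, the quantities $a,\iota\in(0,1]$ decrease, while $h,k,k/\iota$ increase. Moreover,
\begin{equation}\label{wilker}
a\le\frac{2a}{1+a}\le\iota\le\frac{1+a}2,\qquad\mbox{and hence}\qquad k\le2(1-a).
\end{equation}
The two bounds on $\iota$ are Wilker-type inequalities. They amount to
\begin{align*}
(\cosh r-1)(\sinh r+r)-r^2\sinh r&=\sum_{j\ge3\ \rm odd}\big(2^{j-1}-(j-1)^2\big)\frac{r^j}{j!}\ge0,\\
r\sinh r+r^2-4(\cosh r-1)&=\sum_{j\ge4\ \rm even}(j-4)\frac{r^j}{j!}\ge0 .
\end{align*}

The following lemma is proved in Section \ref{aux}.

\begin{lemma}\label{compare}
For every smooth convex body of positive curvature:
\begin{itemize}
\item[(i)] $M_E\le M_0+\dfrac a{\mu(1+E)}$;
\item[(ii)] $H\le m_0\,e\otimes e+Q\,(I-e\otimes e)$;
\item[(iii)] $\theta\ge0$.
\end{itemize}
\end{lemma}

\section{Global and infinitesimal versions of the inequality}\label{infinitesimal}

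In this section we assume Theorem \ref{local}.

\begin{proof}[Proof of Theorem \ref{global}]
By approximation, we may assume that $K$ and $L$ are smooth with positive curvature. Let $x=-\log c$ and
$$
p_0(\lambda)=e^{x\lambda}\big((1-\lambda)h_K+\lambda c\,h_L\big),\qquad\mbox{so that}\qquad p_0''=2xp_0'-x^2p_0 .
$$
Let $p(\lambda)$ be the translate of $p_0(\lambda)$ of maximal measure. By log-concavity and \eqref{strict}, it is unique and depends smoothly on $\lambda$. At $p(\lambda)$ we have $q=0$. Hence $\beta=-\alpha=w$, $a=1$, $\mu=m_0=2w\varphi(w)$, and \eqref{localineq} reads
$$
U_{\xi\xi}\le\left(\frac{1-w^2}\mu-\frac1m\right)U_\xi^2 .
$$
Take $\xi=p'$ and $u(\lambda)=U(p(\lambda))$. Translations do not contribute to the first derivative of $U$, and $U_p=m$. Therefore
$$
u''=U_{\xi\xi}+2xU_\xi-x^2m\le U_{\xi\xi}+\frac{U_\xi^2}m\le\frac{1-w^2}\mu\,(u')^2 .
$$
The first two derivatives of $\Psi(w)$ with respect to $\log w$ are $\mu$ and $(1-w^2)\mu$. So the last inequality says that $\log w$ is concave in $\lambda$, which gives \eqref{main}.
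\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply \eqref{main} to $e^{t_0}K$ and $e^{t_1}K$ with $c=e^{t_0-t_1}$. This gives the concavity in (i). As $t\to-\infty$, the quotient $w(e^tK)/e^{nt}$ has a positive limit, so the slope is at most $n$. If $K$ contains a cube of side $2\rho$, then $\gamma^*(e^tK)\ge\Psi(\rho e^t)^n\ge\Psi(\rho e^t/2)$ for large $t$. So the slope is at least $1$.

For the rest we use the device of \cite{LMNZ}. Let $\lambda_0,\lambda_1>0$ and $\nu\in(0,1)$. Then $\lambda_0K+\lambda_1L$ is the dilate, by the factor
$$
C=\Big(\frac{\lambda_0}{1-\nu}\Big)^{1-\nu}\Big(\frac{\lambda_1}\nu\Big)^{\nu},
$$
of a body of the form $(1-\nu)c^{-\nu}K+\nu c^{1-\nu}L$. By (i) and \eqref{main},
$$
w(\lambda_0K+\lambda_1L)\ge\min(C,C^n)\,w(K)^{1-\nu}w(L)^\nu .
$$
If $\lambda_0+\lambda_1=1$, then $C\le1$. The choice $\nu/(1-\nu)=\lambda_1w(L)^{1/n}/(\lambda_0w(K)^{1/n})$ gives (ii). If $\lambda_0=\lambda_1=1$, then $C\ge1$. The choice $\nu/(1-\nu)=w(L)/w(K)$ gives (iii).
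\end{proof}

\section{Proof of Theorem \ref{local}}\label{proof}

Let $V$ be the span of $h_K$, $\psi$ and the linear functions. Let $\mathcal P$ be the family of bodies $\sigma K-y$, where $\sigma\ge1$ and $y\in\R^n$. Fix $\eps>0$ and set $\theta_\eps=\theta+\eps(1+1/\sigma)$. By Lemma \ref{compare}(iii), $\theta_\eps\ge\eps$. For $p\in\mathcal P$ define a quadratic form on $V\times\R$ by
$$
\B_p(\xi,x)=U_{\xi\xi}-M_0U_\xi^2-\theta_\eps x^2-\frac a\mu\,(U_\xi-\mu x)^2 .
$$
Its maximum over $x$ is attained at $x=aU_\xi/(a\mu+\theta_\eps)$ and equals
\begin{equation}\label{M}
U_{\xi\xi}-MU_\xi^2,\qquad M=M_0+\frac{a\theta_\eps}{\mu(a\mu+\theta_\eps)} .
\end{equation}
We shall show that $\B_p$ is negative definite for every $p\in\mathcal P$. The theorem then follows by letting $\eps\to0$. The main step is the following lemma, proved in Section \ref{aux}.

\begin{lemma}\label{key}
Let $p\in\mathcal P$. Suppose that $\B_p\le0$, and that $\B_p(\xi,x)=0$ for some $(\xi,x)$ with $U_\xi\neq0$. Then there is a smooth $V$-valued function $\xi(\cdot)$, defined near $p$, such that $\xi(p)=\xi$ and the function $\tilde p\mapsto\B_{\tilde p}(\xi(\tilde p),x)$ satisfies $\G\B>0$ at $p$.
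\end{lemma}

Let $\mathcal Z$ be the closed set of those $p\in\mathcal P$ for which $\B_p$ is not negative definite.

\medskip

\textbf{Step 1.} The set $\mathcal Z$ is compact.

If $M>M_E$, then $\B_p$ is negative definite, by \eqref{ehrloc}, \eqref{strict} and \eqref{M}. So $M\le M_E$ on $\mathcal Z$, and Lemma \ref{compare}(i) gives
\begin{equation}\label{cutoff}
\theta_\eps\le a\mu/E\qquad\mbox{on }\mathcal Z .
\end{equation}
We have $k\ge h^2$ and $\mu\le\ell\varphi(\alpha)/\tau$. By \eqref{ids}, it follows that $\eps\le8\varphi(\alpha)/\ell$ on $\mathcal Z$. It is therefore enough to show that $\varphi(\alpha)/\ell\to0$ as $(\sigma,y)\to\infty$.

There is $\rho_0>0$ such that every boundary point of $\sigma K$ lies on a ball of radius $\sigma\rho_0$ contained in $\sigma K$. Let $D$ be the distance from the origin to the boundary of $\sigma K-y$, taken positive when the origin is outside the body. Along a subsequence, one of three cases occurs.

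If $D\to-\infty$, then $u\to1$, so $\ell\to\infty$. If $D$ has a finite limit, then $\sigma\to\infty$, and up to rotations the bodies converge to a half-space. Then $u$ has a limit in $(0,1)$ and $\mathcal I(u)-q\to0$, so again $\ell\to\infty$.

Finally, let $D\to+\infty$. Then $u\to0$, $\beta\ge q/u\ge D$, and $u\ge c_0e^{-(D+2\rho_0)^2/2}$ with a constant $c_0>0$. If $\ell\ge1$, the conditions $u\to0$ and $\alpha+\beta\ge0$ force $\alpha\to\infty$. If $\ell\le1$, then $\alpha\ge D-1$ and $u\le\ell\varphi(\alpha)$, so that $\varphi(\alpha)/\ell\le\varphi(D-1)^2/u\to0$.

\medskip

\textbf{Step 2.} The set $\mathcal Z$ is empty.

Otherwise choose $p\in\mathcal Z$ with the largest value $\sigma_*$ of $\sigma$. By continuity, $\B_{\tilde p}\le0$ for all $\tilde p$ with $\sigma\ge\sigma_*$. There is $(\xi,x)\ne0$ with $\B_p(\xi,x)=0$, and $U_\xi\ne0$ by \eqref{strict}. The function in Lemma \ref{key} is non-positive for $\sigma\ge\sigma_*$ and vanishes at $p$. Hence $\Delta\B\le0$ and $\D\B\le0$ at $p$. This contradicts the lemma. \qed

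\section{Auxiliary results}\label{aux}

\subsection{Differentiation formulas}

A subscript $q$ denotes the derivative at fixed $u$. From $\alpha_q=1/(\ell\varphi(\alpha))$ and $\beta_q=1/(\ell\varphi(\beta))$ we obtain
\begin{equation}\label{dq}
\begin{gathered}
s_q=\frac{2\tau}\kappa,\qquad \ell_q=\frac{\ell q}{\kappa\mu},\qquad r_q=\frac\ell\kappa,\qquad (m_0)_q=-s,\\
\mu_q=\frac{2\sinh r}\ell=\frac sa=\frac{2\tau q}\kappa,\qquad (M_0)_q=\frac s{\mu^2}.
\end{gathered}
\end{equation}
On strips, the derivative in the direction $e$ and the operator $\G$ become
$$
\partial=-\partial_\alpha-\partial_\beta,\qquad \G_0=\tfrac12(\partial^2+\alpha\partial_\alpha+\beta\partial_\beta).
$$
Direct differentiation gives
\begin{equation}\label{d0}
\begin{gathered}
\partial u=q,\quad \partial q=-m_0,\quad \partial\ell=0,\quad \partial s=-2,\quad \partial r=-\ell,\quad \partial P=-s,\\
\partial\mu=(P-1)q,\qquad \G_0u=0,\qquad \G_0q=-q/2,\\
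\G_0m_0=-m_0,\qquad \G_0\mu=m_0,\qquad \G_0r=r,\qquad \G_0P=1+P .
\end{gathered}
\end{equation}
For a general body, define a vector $d$ and numbers $d_1,Z,\Gamma$ by
$$
He=m_0e-\kappa d,\quad d_1=\ip de,\quad Z=\|H\|^2-|He|^2,\quad \Gamma=\kappa(2d_1-\tau|d|^2)-Z/Q .
$$
All of them vanish for a strip. If $q>0$, then $\nabla q=-He$, and \eqref{heat} gives $\G q=-q/2+Z/(2q)$. By the chain rule, every smooth function $F(u,q)$ satisfies
\begin{equation}\label{chain}
\begin{aligned}
\nabla F&=(\partial F)e+\kappa F_q\,d,\\
\G F&=\G_0F+\kappa d_1\,\partial(F_q)+\tfrac12\kappa^2|d|^2F_{qq}+\frac{Z}{2q}F_q .
\end{aligned}
\end{equation}
In particular $\G m_0=-m_0+\Gamma$. Since $\G m=-m$, we get
\begin{equation}\label{Gtheta}
\G\theta=-(\theta+\Gamma).
\end{equation}
The expression $\G m_0$ is a continuous function of $(U,\nabla U,H)$, so \eqref{Gtheta} holds for $q=0$ as well.

When computing at a fixed body we may divide the measure by the constant value of $\mu$ at that body. Then $u,q,H,m,m_0,\mu,Q,\kappa,\theta,\theta_\eps,\Gamma$ and the derivatives of $U$ are divided by this constant, and $M_0,M$ are multiplied by it. All our identities are homogeneous under this change. We refer to it by saying that \emph{we normalize $\mu=1$}.

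\subsection{Proof of Lemma \ref{compare}(i)}

By \eqref{dq}, the quantities $\ell$, $s$ and $r$ increase with $q$. The function $k/h^2=1+(1-\iota)/h^2$ increases with $r$, because its derivative is $(\iota(1+a)-2a)/(rh^2)$, which is non-negative by \eqref{wilker}. So $E$ increases with $q$, by \eqref{ids}. Next, $da/dr=-ak/(2h)$, and \eqref{dq} gives
$$
-(a/\mu)_q=(1+E)\,s/\mu^2=(1+E)(M_0)_q .
$$
As $q\uparrow\mathcal I(u)$ we have $\beta\to\infty$ and $M_0\to\alpha/\varphi(\alpha)=M_E$. Integrating from $q$ to $\mathcal I(u)$, we obtain $(1+E)(M_E-M_0)\le a/\mu$. \qed

\subsection{Proof of Lemma \ref{compare}(ii)}

The argument is modelled on the martingale proof of Bobkov's inequality \cite{BM}. For $(q_1,q_2)=q(\cos\omega,\sin\omega)$, let
$$
\mathcal R(u,q_1,q_2)=m_0\cos^2\omega+Q\sin^2\omega .
$$
This function is smooth, since $m_0=Q$ at $q=0$. We claim that
\begin{equation}\label{superR}
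D^2\mathcal R(W,W)\le q_2\,\mathcal R_{q_2}\qquad\mbox{for every }W=(q_2,W_1,W_2)\in\R^3 .
\end{equation}
By continuity we may assume $q_2\ne0$. Normalize $\mu=1$. Write $W=\sin\omega\,(q,\,\kappa d-m_0,\,qj)$, where the last two entries are the radial and the angular component, and $d,j$ are real numbers. Let $\mathcal E=Q-m_0=t-\tau(1-\iota)$. In polar coordinates, the difference of the two sides of \eqref{superR}, divided by $\sin^2\omega$, equals
\begin{equation}\label{polar}
-(A_1+B_1j^2)\cos^2\omega-(A_2+B_2j^2)\sin^2\omega+4Cj\sin\omega\cos\omega,
\end{equation}
where
\begin{gather*}
A_1=2\mathcal E-2\G m_0,\qquad A_2=-2\G Q,\qquad B_1=-q(m_0)_q-2\mathcal E,\qquad B_2=2\mathcal E-qQ_q,\\
C=\partial\mathcal E+\kappa d\,\mathcal E_q-\mathcal E(\kappa d-m_0)/q .
\end{gather*}
Here $\G$ is given by \eqref{chain} with the vector $de$ and with $Z=0$. From \eqref{dq} and \eqref{d0},
\begin{gather*}
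qQ_q=Q(1-1/a),\qquad q\,\partial Q=Q\mathcal E,\qquad q\,\partial m_0=tQ+\kappa-m_0^2,\\
\G_0Q=-\frac{Q\tau}t(1-\iota),\qquad \kappa\,\partial(Q_q)=\frac{2Q\tau^2}t(1-\iota),\\
\kappa^2Q_{qq}=-\frac{Q\tau^2}t\big(2(1-\iota)+t\iota(1-a)\big).
\end{gather*}
Put $o=1-\tau d$. Using \eqref{wilker}, we find
\begin{gather*}
A_1=2Q(1-a+ao^2),\qquad A_2\ge\frac{2Q\tau}t(1-\iota)o^2,\\
B_1=2\tau(1-\iota),\qquad B_2=2t+\tau(\iota/a+\iota-2)\ge2t,\\
qC=Q\big(\tau(\iota-a)o-t(1-a+ao)\big).
\end{gather*}
Now $q^2=tQ$, $1-a+ao^2\ge(1-a+ao)^2$, and $0\le\iota-a\le1-\iota$. Hence
$$
q\sqrt{A_1B_2}+q\sqrt{A_2B_1}\ge2Qt\,|1-a+ao|+2Q\tau(1-\iota)|o|\ge2q|C| .
$$
By the arithmetic-geometric mean inequality, \eqref{polar} is non-positive. This proves \eqref{superR}.

Given a unit vector, choose coordinates in which it is the first basis vector and $e$ lies in the $(x_1,x_2)$-plane. Let $F=\eta+(1-2\eta)1_K$ with a small $\eta>0$. Let $f_0(x_2)$ and $f_1(x_2)$ be the Gaussian integrals of $F$ and of $x_1F$ over all variables except $x_2$. Let $(\mathsf B_T)$ be a standard Brownian motion, with semigroup $(\mathsf P_T)$. For $0\le T<1$, the process
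$$
(u,q_1,q_2)=\big(\mathsf P_{1-T}f_0,\ \mathsf P_{1-T}f_1,\ \sqrt{1-T}\,(\mathsf P_{1-T}f_0)'\big)(\mathsf B_T)
$$
stays in a compact subset of the domain of $\mathcal R$. By It\^o's formula and \eqref{superR}, $\mathcal R$ is a supermartingale along it. As $T\to1$, the process converges in probability to $(f_0,f_1,0)(\mathsf B_1)$.

Among $[0,1]$-valued functions of $x_1$ with given Gaussian integral and first moment, the indicator of the interval $[\alpha,\beta]$ maximizes the integral against $(x_1-\alpha)(\beta-x_1)$, and hence against $1-x_1^2$. Therefore
$$
\int(1-x_1^2)F\,d\gamma\le\mathbb E\,\mathcal R\big(f_0(\mathsf B_1),f_1(\mathsf B_1),0\big)\le\mathcal R\Big(\int Fd\gamma,\int x_1Fd\gamma,\int x_2Fd\gamma\Big).
$$
It remains to let $\eta\to0$. \qed

\subsection{Constraints on $H$, and proof of Lemma \ref{compare}(iii)}

Normalize $\mu=1$. Let $\zeta\in[0,1]$, and write $\tau d=\delta e+v$ with $v\perp e$. Put
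\begin{equation}\label{XYS}
g=\tau+\zeta t,\quad b=\frac\theta{aQ},\quad X=\frac{\delta^2+|v|^2}g,\quad Y=\frac{\theta+\Gamma}{aQ},\quad S=Y-(1-g)X .
\end{equation}
By the definition of $\Gamma$,
\begin{equation}\label{Yup}
1+b-Y=|e-\tau d|^2+\frac Z{aQ^2}\ge0 .
\end{equation}

\begin{lemma}\label{constraints}
Suppose that $H+(M_0+a\zeta)q^2\,e\otimes e\ge0$. Then $0\le\delta\le g\le1$, and:
\begin{itemize}
\item[(a)] $S\ge0$;
\item[(b)] $X\le1$ if $a\ge1/2$;
\item[(c)] $X\le\delta+(1-\delta/g)b$;
\item[(d)] $S\ge(b+2\delta)(1-ab)-(1+ag)X$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide the given matrix by $aQ$. By \eqref{ids}, in the decomposition $\R e\oplus e^\perp$ we get
$$
A=\begin{pmatrix}g-\delta&-v^{\top}\\-v&B\end{pmatrix},\qquad \tr B=b+\delta,\qquad S=b+2\delta-X-a(|v|^2+\|B\|^2).
$$
By Lemma \ref{compare}(ii), $0\le A\le\Pi:=\operatorname{diag}(g,a^{-1}I)$. Hence $0\le\delta\le g$ and $A\Pi^{-1}A\le A$. The trace of the last inequality is (a). Its first entry gives $|v|^2\le\delta(g-\delta)/(ag)$. For $a\ge1/2$ this yields $X\le(\delta/g)(2-\delta/g)\le1$, which is (b). Finally, $A\ge0$ implies $|v|^2\le(g-\delta)(b+\delta)$ and $\|B\|\le b+\delta$. These give (c) and (d).
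\end{proof}

We can now prove Lemma \ref{compare}(iii). Apply \eqref{ehrloc} to translations and use Lemma \ref{compare}(i). This shows that the hypothesis of Lemma \ref{constraints} always holds with $\zeta=1$. Then $g=1$, and (a) together with \eqref{Gtheta} gives $\G\theta\le0$ for every body.

Let $(\mathsf B_T)$ be a Brownian motion in $\R^n$, and let $K^T=(K-\mathsf B_T)/\sqrt{1-T}$. By It\^o's formula, $\theta(K^T)$ has drift $\G\theta/(1-T)\le0$. By the Cauchy--Schwarz inequality, $|\theta|\le2\sqrt{2n\min(u,1-u)}$. So $\theta(K^T)$ is a bounded supermartingale. It tends to $0$ almost surely as $T\to1$, because $\gamma(K^T)$ tends to $0$ or $1$. Hence $\theta(K)\ge0$. \qed

\subsection{Proof of Lemma \ref{key}: the computation}

Scale $(\xi,x)$ so that $U_\xi=\mu$, and normalize $\mu=1$. Put $\zeta=1-x$. By \eqref{M},
$$
0<x<1,\qquad a\zeta=x\theta_\eps,\qquad M=P+a\zeta .
$$
The form in \eqref{M} is non-positive on $V$ and vanishes at $\xi$. Its restriction to translations shows that Lemma \ref{constraints} applies with this $\zeta$. Moreover, $U_{\xi\xi'}=MU_{\xi'}$ for all $\xi'\in V$. Take for $\xi'$ the translations and $p$ itself. With \eqref{heat}, this gives
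\begin{equation}\label{first}
\nabla U_\xi=Mq\,e,\qquad \Delta U_\xi=-1-Mm .
\end{equation}

Let $j=j_1e+j'$ be a vector, with $j'\perp e$, to be chosen below. Set
$$
\Lambda_0=x+j_1,\qquad \Lambda=\Lambda_0I+e\,j'^{\top}-j'e^{\top}.
$$
Then $\Lambda^{\top}e=xe+j$. Since $H\ge0$ on $e^\perp$, we have $\tr(\Lambda^{\top}H\Lambda)\le m(\Lambda_0^2+|j'|^2)$. At the body with support function $\sigma'(p-\ip y\cdot)$, define $\xi(\cdot)$ to be $\xi+\ip{\Lambda y}\cdot$. Let $f=U_{\xi(\cdot)}$ and $f_2=U_{\xi(\cdot)\xi(\cdot)}$; that is,
$$
f=U_\xi-\ip{\Lambda y}{\nabla U},\qquad f_2=U_{\xi\xi}-2\ip{\Lambda y}{\nabla U_\xi}-\ip{H\Lambda y}{\Lambda y}.
$$
The antisymmetric part of $\Lambda$ pairs to zero with Hessians. So \eqref{heat} and \eqref{first} give, at $p$,
\begin{gather*}
\G f=-\tfrac12+\Lambda_0m,\qquad \G f_2=-M+2\Lambda_0(1+Mm)-\tr(\Lambda^{\top}H\Lambda),\\
\nabla f=q\big((P-1)e-l\big),\qquad\mbox{where}\quad l=j-(1+a)\zeta e .
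\end{gather*}
Let $\chi=\nabla f-\nabla\mu$. Write the last term of $\B$ as $a\mu(f/\mu-x)^2$, and use \eqref{Gtheta} and the product rule $\G(FG)=F\G G+G\G F+\ip{\nabla F}{\nabla G}$. We obtain $\G\B=\J+\eps x^2/(2\sigma)$, with $\eps$ normalized like $\theta$, where
\begin{equation}\label{J}
\begin{aligned}
\J={}&2\Lambda_0-\tr(\Lambda^{\top}H\Lambda)+x^2(\theta+\Gamma)+a(1-x^2)\,\G\mu\\
&-\big[\G M_0+P|\nabla f|^2+2\ip{\nabla M_0}{\nabla f}+a|\chi|^2\big]\\
&-2\zeta\ip{\nabla a}\chi-\zeta^2\big(\G a+\ip{\nabla a}{\nabla\mu}\big).
\end{aligned}
\end{equation}
It suffices to choose $j$ so that $\J\ge0$. Assume for now that $q>0$. We evaluate the terms of \eqref{J} by \eqref{chain}.

For $\mu$ we have $\partial(\mu_q)=-2\cosh r$, $\kappa\mu_{qq}=2(\cosh r-t/a)$ and $\kappa\cosh r=\tau^2(k+\iota)$. Hence
\begin{gather*}
\nabla\mu=q\big((P-1)e+2\tau d\big),\qquad \chi=-q(l+2\tau d),\\
\G\mu=m_0-\tau^2k(2d_1-|d|^2)-\Gamma/a .
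\end{gather*}

For $M_0$ we have $\partial((M_0)_q)=-2-4t(P-1)$ and $\kappa(M_0)_{qq}=2\tau(1-4t)$. Hence
\begin{align*}
q\nabla M_0&=-\big(2t+P(P-1)q^2\big)e+2t\kappa d,\\
\G M_0&=m_0+4tP+P(P-1)^2q^2-\Gamma-4t\kappa\big((P-1)d_1+\tau|d|^2\big).
\end{align*}
Since $a\tau q^2=t\kappa$ and $(P+a)q^2=aQ-m_0$, the square bracket in \eqref{J} equals
$$
m_0+4t(1+\ip le)-\Gamma+(aQ-m_0)|l|^2 .
$$

For $r$ we have $\nabla r=-\ell(e-d)$ and
\begin{gather*}
\partial(r_q)=r_q\big((P-1)q-s\big),\qquad \kappa r_{qq}=r_q\big((2\tau-1)q+s\tau+\ell^2q/2\big),\\
P\ell q=rt-\ell^2\tau h/2,\qquad \ell^2=4\tau h^2/(\iota t).
\end{gather*}
Put $T_0=1-2(1+\tau)d_1+(3\tau-\frac12)|d|^2$. Then
$$
\G r+\ip{\nabla r}{\nabla\mu}=\tau\Big(r+\frac{\ell^2h}2\Big)|e-d|^2+2\tau hT_0+\frac{rZ}{2t\kappa}.
$$
The first two derivatives of $a$ in $r$ are $-ak/(2h)$ and $a\big((1+h^2)k/(2h^2)-1\big)$. Therefore $q\nabla a=ak\tau(e-d)$ and
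$$
-\big(\G a+\ip{\nabla a}{\nabla\mu}\big)=a\tau\Big(ka+\frac{1-a}t\Big)|e-d|^2+ak\tau T_0+\frac{EZ}Q .
$$

Let $\J_0$ be the value of $\J$ for $j=0$. Substituting the formulas above and using $4t=2-2m_0$, we get
\begin{align*}
\J_0={}&2x^2\Gamma+2a\zeta+a\zeta^2(1+a)\big(m_0-Q(1+a)\big)-a(1-x^2)\tau^2k(2d_1-|d|^2)\\
&+2a\zeta k\tau\ip{e-d}{2\tau d-(1+a)\zeta e}-\zeta^2\big(\G a+\ip{\nabla a}{\nabla\mu}\big).
\end{align*}
Here $2a\zeta=2x^2\theta_\eps+2a\zeta^2$ and $2+(1+a)(m_0-Q(1+a))=1-a+\tau k(1+a)$. Among the terms with the factor $k$, those of degree $0$ and $1$ in $d$ cancel. Using also $t+\tau|e-d|^2=|e-\tau d|^2+t\tau|d|^2$, we arrive at
\begin{equation}\label{J0}
\begin{aligned}
\J_0={}&2x^2(\theta_\eps+\Gamma)-2ak\zeta x\,\tau^2|d|^2\\
&+a\zeta^2\Big(\frac{1-a}t|e-\tau d|^2+\frac{EZ}{aQ}+\tau\big(1-a-\tfrac k2+ka\big)|d|^2\Big).
\end{aligned}
\end{equation}
By \eqref{wilker}, the last summand is non-negative and $(1-a)/t\ge QE$. By \eqref{Yup}, the second line of \eqref{J0} is at least $aQ\zeta^2E(1+b-Y)$.

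The terms of \eqref{J} which contain $j$ give
\begin{align*}
\J-\J_0&\ge2x(\theta_\eps-\theta)j_1-2a\zeta k\tau\ip dj-(aQ+\theta)|j|^2\\
&\ge-x^2(\theta_\eps-\theta)-2a\zeta k\tau\ip dj-(aQ+\theta_\eps)|j|^2 .
\end{align*}
We choose $j=-a\zeta k\tau d/(aQ+\theta_\eps)$. In addition to \eqref{XYS}, put
$$
z=\frac{\theta_\eps}{aQ},\qquad \rho=\frac\zeta x=\tau\iota z,\qquad c=\rho^2E,\qquad R=1-\frac{kz}{2(1+z)} .
$$
We have shown that $\J\ge aQx^2\mathcal F$, where
\begin{equation}\label{F}
\mathcal F=c(1+b-Y)+2Y+(z-b)-2kzRgX .
\end{equation}

If $q=0$, take $j=0$. The expression \eqref{J} depends continuously on $(U,\nabla U,H)$. Letting $q\to0$ in \eqref{J0}, so that $k\to0$, we get $\J_0\ge2x^2(\theta_\eps+\Gamma)$. This is non-negative by Lemma \ref{constraints}(a). It remains to prove that $\mathcal F\ge0$ when $q>0$.

\subsection{Proof of Lemma \ref{key}: the sign of $\mathcal F$}

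We have $0\le b\le z$. Since $p\in\mathcal Z$, inequality \eqref{cutoff} gives $\rho E\le1$. Together with $1-g=t/(1+\rho)$, this yields
\begin{equation}\label{range}
kz\le2t,\qquad c\le\rho\le2t\tau\iota/k,\qquad \tau\le g\le R .
\end{equation}
Define
$$
\vartheta=\frac{kzRg}{1-g}=\frac{kz}t\,\tau(1+\iota z)R\le2\tau(1+\iota z)R .
$$
By \eqref{Yup} and \eqref{F}, we have $Y\le1+z$ and
\begin{equation}\label{F1}
\mathcal F\ge\min(c,1)(1+z-Y)+2S-2(\vartheta-1)(1-g)X .
\end{equation}
As $S\ge0$, we may assume that $\vartheta>1$. Put
$$
J=\frac k\iota(1+\iota z)R^2,\qquad C=1-g+Jg\le\max(1,J).
$$
Then $2(\vartheta-1)(1-g)\le\vartheta^2(1-g)/2=cJg$. Hence
\begin{equation}\label{F2}
\mathcal F\ge c(1+z-CX)+(2-c)S\qquad\mbox{if }c\le1 .
\end{equation}
We distinguish three cases according to the size of $k/\iota=r\coth r-1$. The numerical bounds on $a,h,\iota,k$ come from their monotonicity in $r$.

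\medskip

\textbf{Case 1:} $k\le\iota$. Then $r<2$ and $a>1/2$, so $X\le1$ by Lemma \ref{constraints}(b). If $c\le1$, then \eqref{F2} gives $\mathcal F\ge0$, because $C\le1+z$. If $c>1$, then $k<1/2$ by \eqref{range}, and \eqref{F} gives $\mathcal F\ge1+z+Y-2kz>0$.

\medskip

\textbf{Case 2:} $\iota<k\le2\iota$. Then $r>1.9$, so $a<0.6$, $\iota<0.8$ and $k>0.76$. By \eqref{range}, $c\le\iota/(2k)\le1/2$. Also $1<\vartheta\le2\tau(1+2t)$, which forces $t\le0.82$. Let $y=kz/2\le0.82$. Since $z\le2.64y$,
$$
J\le2(1+y)\Big(\frac{1+1.64y}{1+2.64y}\Big)^2\le2 .
$$
The last step is equivalent to $1.64^2y^2\le1+y$. Thus $C\le1+g$.

Suppose first that $X\le z$. By \eqref{range},
$$
gz=\frac\rho{1+\rho}\Big(\frac1\iota+z\Big)\le\frac{2t\tau}k\cdot\frac{k+2t\iota}{k+2t\tau\iota}\le\frac{2t\tau}{0.76}\cdot\frac{1+2t}{1+2t\tau}\le1,
$$
because $2t\tau(0.24+2t)\le0.12+16/27<0.76$. So $CX\le1+z$, and \eqref{F2} applies.

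Suppose now that $X>z$. By Lemma \ref{constraints}(c), $b\le z<X\le g\le1$ and $\delta\ge g(X-b)/(g-b)$. Inserting this in Lemma \ref{constraints}(d) gives
$$
S\ge\frac{g+b}{g-b}\big((1-ag)X-b(1-ab)\big).
$$
Since $S\ge0$, it follows that
\begin{equation}\label{Xbound}
(1-ag)X\le S+b(1-ab).
\end{equation}
We need two more estimates. First, $g\le R\le(1+0.62b)/(1+b)$ and $a<0.6$, so
\begin{align*}
(1+b)(1-ag)-(1+g)b(1-ab)&=1-gb-a(g+gb-gb^2-b^2)\\
&\ge\frac{0.4-0.972(b-b^3)+0.208b^2}{1+b}>0,
\end{align*}
as $b-b^3\le0.385$. Second, $(1+0.8z)(1+0.62z)^2\le1.2(1+z)^2$ for $0\le z\le1$. Hence $C\le1.2k/\iota$ and $cC\le0.6$. These two estimates and \eqref{Xbound} give
$$
cCX\le c(1+b)+\frac{0.6}{0.4}\,S\le c(1+z)+(2-c)S,
$$
and \eqref{F2} applies again.

\medskip

\textbf{Case 3:} $k>2\iota$. Then $r>2.9$, so $a<1/3$, $\iota<0.62$, $k>1.18$ and $h>0.89$. Thus $z\le1.7t$ and
$$
(1+\iota z)R\le\frac{(1+0.62z)(1+0.41z)}{1+z}\le1+0.172z\le1+0.3t .
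$$
So $\vartheta-1\le1-1.4t-0.6t^2$. As $\vartheta>1$, we get $t<0.58$ and $z<1$. We claim that
\begin{equation}\label{claim}
\delta\ge0.78\,gX .
\end{equation}
Assume this for the moment. Lemma \ref{constraints}(c) gives $b+2\delta\ge X+\delta(g+b)/g$. Hence, by Lemma \ref{constraints}(d),
$$
S\ge(g+b)\big(0.78(1-ab)-a\big)X\ge0.44\,\tau^2X .
$$
Since $t^3\ge0.48t-0.128$,
$$
0.44\tau^2-t(1-1.4t-0.6t^2)\ge0.3632-1.592t+1.84t^2>0 .
$$
As $1-g\le t$, we conclude that $S\ge(\vartheta-1)(1-g)X$. So $\mathcal F\ge0$ by \eqref{F1}.

To prove \eqref{claim} we compare the body with a wedge. We have $s/\ell=t/(\tau h)<1.552$. Hence
$$
\beta\ell=r(1+\ell/s)>4.76,\qquad \beta(\beta-2\alpha)=\beta(3\ell-s)/2>1,\qquad \beta^2\ge2r>1 .
$$
Let $K'$ be the body with support function $p$, and let $\Sigma$ be its strip. Choose coordinates so that $x_1=\ip xe$ and $v$ points along the $x_2$-axis. For $\omega\in[0,\pi/2]$ put
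$$
x'=x_1\cos\omega-x_2\sin\omega,\qquad G=(x_1-\alpha)(\beta-x') .
$$
We return to the unnormalized measure. The sets $K'$ and $\Sigma$ have the same measure and barycenter, and $G_+=G\,1_{\{x_1>\alpha\}}+|x_1-\alpha|(x'-\beta)_+$. Therefore
\begin{align*}
aQ\big(|v|\sin\omega-\delta\cos\omega\big)&=\int(1_{K'}-1_\Sigma)G\,d\gamma\\
&\le\int_{\{x_1>\beta\}}G\,d\gamma+\int|x_1-\alpha|(x'-\beta)_+\,d\gamma .
\end{align*}
For $y\ge\beta$ we have $y^2-1\ge\max(0,2\alpha y)$. So, conditionally on $x'=y$, the second moment of $x_1-\alpha$ is
$$
(y\cos\omega-\alpha)^2+\sin^2\omega\le(y-\alpha)^2 .
$$
The sum of the last two integrals is thus at most
$$
(1-\cos\omega)\int_\beta^\infty y(y-\alpha)\varphi(y)\,dy\le(1-\cos\omega)\,\ell\varphi(\beta)\Big(1+\frac1{\beta\ell}\Big).
$$
Since $aQ=\ell\varphi(\beta)(1+h)$, we obtain
$$
|v|\sin\omega+(0.641-\delta)\cos\omega\le0.641\qquad\mbox{for all }\omega\in[0,\pi/2].
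$$
If $\delta\le0.641$, this gives $gX=\delta^2+|v|^2\le1.282\,\delta$. If $\delta>0.641$, then $g-\delta\le\delta(2g-1)$. Put $z'=z/(1+z)\le1/2$ and note that $g\le R\le1-z'/2$. Lemma \ref{constraints}(c) then gives
$$
gX\le\delta\big(g+(2g-1)z\big)\le\delta(1+z'/2)\le1.25\,\delta .
$$
In both cases \eqref{claim} holds. This completes the proof of Lemma \ref{key}. \qed

\subsection{Additional remarks}

We record what is not proved here. For symmetric $K$ and $L$, the intersection over $c>0$ of the bodies in \eqref{main} is the logarithmic combination of $K$ and $L$. We do not know whether \eqref{main} holds for this intersection. That would be the optimal form of the Gaussian log-Brunn--Minkowski inequality. We also do not know whether the scalar dilations in Corollary \ref{cor}(i) can be replaced by diagonal ones, as they can in \cite{CFM}.

The left-hand side of \eqref{main} involves the best translate of the combination. So for non-symmetric centered bodies, Theorem \ref{global} does not contain \eqref{bilinear}. Finally, Theorem \ref{global} does not settle the conjecture of Livshyts \cite{Li}, which concerns the best dimension-dependent profile for $c=1$ alone.

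\end{document}
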